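\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\n}{\noindent}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}

\newtheorem{thm}{Theorem}
\newtheorem{pro}[thm]{Proposition}

\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}

\begin{center}
{\bf INFINITESIMAL HOLONOMY AND PSEUDOCONVEX DOMAINS IN PROJECTIVE MANIFOLDS
WITHOUT PLURISUBHARMONIC EXHAUSTIONS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{.3in}

\n Abstract: \ Diederich and Fornaess ([\ref{D-F}]) found a pseudoconvex domain
with real analytic boundary, in a non-K\"ahler manifold, that has no
plurisubharmonic exhaustion function. We show that the K\"ahler condition does
not rule out such domains: they exist in rational projective manifolds of every
dimension $n\ge 3$. The obstruction comes from the infinitesimal holonomy of a
family of singular curves in the boundary. In K\"ahler manifolds of dimension at
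least five, there are examples that contain no compact complex curve.
\bigskip

\centerline{1. INTRODUCTION}
\medskip

In [\ref{D-F}], Diederich and Fornaess constructed a relatively compact
pseudoconvex domain with real analytic boundary that is not weakly 1-complete,
that is, has no plurisubharmonic exhaustion function. It cannot even be
exhausted by relatively compact pseudoconvex subdomains. Their domain is a disc
bundle over a Hopf manifold, so the ambient manifold is not K\"ahler. Diederich
and Ohsawa then proved that every disc bundle over a compact K\"ahler manifold
{\em is\/} weakly 1-complete ([\ref{D-O2}]); see [\ref{Se}] and [\ref{A-L-S}] for
recent work on bundles with higher dimensional fibers. Plurisubharmonic
exhaustions also exist on all relatively compact pseudoconvex domains in
K\"ahler manifolds of positive bisectional curvature ([\ref{E}]) and in
infinitesimally homogeneous manifolds ([\ref{Hi}]). This leaves a basic question
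about the Levi problem (for background, see [\ref{O}]): {\em is every relatively
compact, smoothly bounded pseudoconvex domain in a K\"ahler manifold weakly
1-complete?} Some regularity of the boundary has to be assumed, as the complement
of an exceptional curve in a projective surface shows. As far as we know, the
question has been open even for real analytic boundaries in projective
manifolds.

We answer it in the negative. Our examples are related to an observation that Straube
and Sucheston made in their work on the $\bar\partial$-Neumann problem
([\ref{S-S}]): on a leaf of a Levi foliation, the cohomology class of D'Angelo's
form $\alpha$ is the infinitesimal holonomy of the leaf. We consider compact
leaves that are singular. There the class need not have a harmonic
representative, whether or not the ambient manifold is K\"ahler. Section~2
collects what we need about $\alpha$ and about flat disc bundles. In section~3,
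we show that any flat disc bundle over a connected projective curve, however
singular, is a slice of a pseudoconvex domain with real analytic boundary in a
projective manifold. A suitable choice of holonomy gives the counterexample
(Theorem~\ref{thm1}). In section~4, we show that for a class of these domains, a
plurisubharmonic exhaustion exists precisely when the equation $dh=-\alpha$
studied in [\ref{S-S}] can be solved (Proposition~\ref{pro2}). We also give
examples without compact curves (Theorem~\ref{thm3}).
\bigskip

\centerline{2. THE FORM $\alpha$ AND FLAT DISC BUNDLES}
\medskip

We call an open subset of a complex manifold pseudoconvex if it is locally Stein.
For a smooth boundary, this is equivalent to Levi's condition. An exhaustion of
$\Omega$ is a function $u$ all of whose sublevel sets $\{u<c\}$ are relatively
compact in $\Omega$; plurisubharmonic exhaustions are not required to be
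continuous. If $L$ and $V$ are vectors of type $(1,0)$, we write $u_L$ for
$\partial u(L)$ and $u_{L\bar V}$ for the complex Hessian of $u$ applied to $L$
and $V$.

Let $\Omega$ be a smoothly bounded pseudoconvex domain with defining function
$\rho$. A complex tangential vector $L$ at a boundary point is a null vector if
$\rho_{L\bar L}=0$. Since the Levi form is semidefinite, $\rho_{L\bar V}$ then
vanishes for all complex tangential $V$. So there is a number $\alpha(L)$ with
\begin{equation}\label{eq1}
\rho_{L\bar V}=\alpha(L)\,\overline{\rho_V}\qquad\text{for all }V\text{ of type }
(1,0).
\end{equation}
Setting $\alpha(L+\bar L)=2\,\text{Re}\,\alpha(L)$ gives a real one form on the
null directions. It is the restriction of D'Angelo's form ([\ref{DA}],
[\ref{B-S}]). It is immediate from (\ref{eq1}) that replacing $\rho$ by $e^h\rho$
replaces $\alpha$ by $\alpha+dh$. We say that $\alpha$ is exact if there is a real
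function $h\in C^\infty(b\Omega)$ such that
\begin{equation}\label{eq2}
dh=-\alpha\qquad\text{on all null directions.}
\end{equation}
This does not depend on $\rho$. On a Levi flat hypersurface, (\ref{eq2}) can be
solved exactly when the Levi foliation is defined by a closed one form, and the
periods of $\alpha$ on a leaf give its infinitesimal holonomy ([\ref{S-S}],
Proposition~2 and Remark~3; [\ref{C-C}], Example~2.3.15).

Our domains are built from the following data. Let $Z\subset\PP^N$ be a connected
projective variety of pure dimension, $1\le\dim Z<N$, with at most finitely many
singular points. Fix $x_0\in Z$ and a representation of $\pi_1(Z,x_0)$ in
$SU(1,1)$. As $Z$ is a deformation retract of a neighborhood, the representation
defines a flat vector bundle $F$ of rank two near $Z$ in $\PP^N$. It has trivial
determinant and carries a parallel Hermitian form $Q$ of signature $(1,1)$. Denote
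by $\PP(F)$ the bundle of lines in $F$. A local parallel frame $s_0,s_1$ with
$Q(v_0s_0+v_1s_1)=|v_1|^2-|v_0|^2$ gives a fiber coordinate $w=v_1/v_0$ on
$\PP(F)$, which we call a flat coordinate. Let
$$D:=\{[v]\in\PP(F)|_Z \mid Q(v)<0\}.$$
This is a flat disc bundle over $Z$; in a flat coordinate it is given by $|w|<1$.
Vectors and paths along which $w$ is constant are called horizontal, and the
leaves are the maximal sets connected by horizontal paths over $Z$. Parallel
transport along the loops in $Z$ at $x_0$ gives the holonomy group
$\Gamma\subset SU(1,1)$.

We fix a real analytic Hermitian metric $H$ on $F$ with respect to which $Q$ has
the eigenvalues $\pm1$. (Start with any real analytic metric $H_1$, which exists
by [\ref{G1}]. Write $Q(v)=H_1(Av,v)$, and put $H(v)=H_1(|A|v,v)$.) Then $Q/H$ is
a real analytic function on $\PP(F)$ with values in $[-1,1]$. Its restriction to
a fiber has just two critical points, where it takes the values $\pm 1$. We
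choose a neighborhood $G$ of $Z$ in $\PP^N$ such that $F$ and $H$ are defined near
$\overline G$.

At $x_0$, we use a frame in which also $H(v)=|v_0|^2+|v_1|^2$. An element $\gamma$
of $\Gamma$ maps $v=s_0+ws_1$ to $(a+bw)s_0+(\bar b+\bar aw)s_1$, where
$|a|^2-|b|^2=1$. The induced M\"obius transformation, also denoted by $\gamma$,
therefore satisfies
\begin{equation}\label{eq3}
|\gamma'(w)|=\frac{1}{|a+bw|^{2}}=\frac{H(v)}{H(\gamma v)},\qquad |w|=1.
\end{equation}

\begin{rem}\label{rem1}
The form $\alpha$ is closed on every complex submanifold of the boundary
([\ref{B-S}]). If the submanifold is compact and K\"ahler, Hodge theory allows one
to choose $\rho$ so that the local primitives of $\alpha$ on it are pluriharmonic.
This is the linear model for the use of harmonic maps in [\ref{D-O2}]. On a
rational curve with a node, there is no such choice unless the period of $\alpha$
through the node vanishes, since a harmonic primitive would be constant on the
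normalization. The issue is thus whether such a curve can lie, with nonzero
period, in the boundary of a relatively compact pseudoconvex domain in a K\"ahler
manifold.
\end{rem}
\medskip

\centerline{3. DOMAINS IN PROJECTIVE MANIFOLDS}

\begin{thm}\label{thm1}
Let $n\ge3$. There are a rational projective manifold $X$ of dimension $n$ and a
pseudoconvex domain $\Omega\subset X$ with connected real analytic boundary such
that:
\begin{itemize}
\item[(a)] $b\Omega$ is strictly pseudoconvex outside a compact set of real
dimension three;
\item[(b)] the only irreducible compact analytic subset of $\Omega$ of positive
dimension is one smooth curve;
\item[(c)] some compact subset of $\Omega$ is not contained in any pseudoconvex
open set that is relatively compact in $\Omega$.
\end{itemize}
In particular, $\Omega$ has no plurisubharmonic exhaustion function.
\end{thm}

The last statement follows from (c), because the sublevel sets of a
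plurisubharmonic function are pseudoconvex. Some comments precede the proof.

\begin{rem}\label{rem2}
The dimension in Theorem~\ref{thm1} cannot be lowered. In a complex surface, a
relatively compact pseudoconvex domain whose boundary is connected, real analytic,
and strictly pseudoconvex somewhere is holomorphically convex ([\ref{D-O1}]). We
make no claim about domains with Levi flat boundary.
\end{rem}

\begin{rem}\label{rem3}
If one does not insist on (b), there is a simple picture. Take for $Z$ a plane
cubic with a node, view the disc as the upper half plane, and let the generator of
$\pi_1(Z)=\mathbb{Z}$ act by $w\mapsto 2w$. The leaf $w=0$ is a copy of $Z$ in the
boundary of $D$, with nontrivial infinitesimal holonomy. The leaf through $w=i$ is
an infinite chain of rational curves in $D$ that accumulates on it. Every
plurisubharmonic function is constant on this chain. Part (b) shows that the
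phenomenon does not depend on the presence of such chains.
\end{rem}

\begin{rem}\label{rem4}
Several ingredients are familiar from other settings. Infinite chains of compact
curves obstruct the convexity of covering spaces; this goes back to Nori, see
[\ref{N}]. Non-unitary flat bundles on cycles of rational curves occur in Ueda
theory ([\ref{K}]). The use of dense leaves to force functions to be constant is
due to Grauert ([\ref{G3}]), and the boundary distance argument in the second
stage below is in the spirit of [\ref{Hi}].
\end{rem}
\medskip

The proof has three stages. First we realize $D$ as a slice of a pseudoconvex
domain in a K\"ahler manifold; this works for all the data of section~2. Next we
show how the holonomy obstructs pseudoconvex exhaustions. Finally, when $Z$ is a
curve, we replace the K\"ahler manifold by a projective one.

We begin by making $Z$ exceptional. Let $f=(f_1,\ldots,f_k)$ be homogeneous
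polynomials of a common degree $d$ that generate the ideal sheaf of $Z$. For a
positive integer $m$, affine coordinates $z$ on $\PP^N$, and a flat coordinate $w$,
put
\begin{equation}\label{eq4}
\psi(z,w):=m\log(1+|z|^2)+\log H(s_0+ws_1).
\end{equation}
The form $i\partial\bar\partial\log H(s_0+ws_1)$ extends to a global form on
$\PP(F)$ (the curvature of the dual of the tautological bundle), and it is positive
along the fibers. By compactness of $\PP(F)|_{\overline G}$, we may fix $m$ so
large that $i\partial\bar\partial\psi$ is a K\"ahler form on $\PP(F)|_G$.

Choose a homogeneous polynomial $g$ of degree $d+m$ such that $\{g=0\}$ is smooth,
avoids the singular points of $Z$, and meets $Z$ transversally. Let $Y$ be the
blow-up of $\PP^N$ along the submanifold $Z\cap\{g=0\}$, and let $Y^\circ$ be the
complement in $Y$ of the strict transform of $\{g=0\}$. We use the same symbols for
objects on $\PP^N$ and for their pullbacks to $Y$. Consider
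$$t:=f/g.$$
Near a point of the center of the blow-up, there are coordinates $(x',x'',x_N)$ in
which $Z=\{x'=0\}$, $g=x_N$, and $f=Mx'$, with a holomorphic matrix $M$ that is
injective at each point. The part of $Y^\circ$ over this neighborhood has the
coordinates $(\xi,x'',x_N)$, where $x'=x_N\xi$, and there $t=M\xi$. We conclude
that $t$ is a holomorphic section of $\OO(-m)^{\oplus k}$ on $Y^\circ$, that $(z,t)$
is an immersion, and that $|t|\to\infty$ at $Y\backslash Y^\circ$. Moreover, the zero
set of $t$ projects isomorphically onto $Z$. We identify it with $Z$ from now on.

For a constant $\kappa>0$, define a real analytic function on $Y^\circ$ by
$$\varphi:=\kappa\,(1+|z|^2)^m\,|t|^2 .$$
Up to the factor $\kappa$, this is the squared Fubini-Study length of $t$. The sets
$\{\varphi\le1\}$ are compact, and they shrink to $Z$ as $\kappa\to\infty$. Take
$\kappa$ so large that $\{\varphi\le 1\}$ lies over $G$, and such that $1$ is a
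regular value of $\varphi$ (Sard's theorem). Let $U$ be the component of
$\{\varphi<1\}$ that contains $Z$. Denote by $X_0$ the total space of $\PP(F)$ over
the part of $Y$ that lies over $G$, and by $p\colon X_0\to Y$ the projection. The
manifold $X_0$ has dimension $N+1$. It is K\"ahler: add the pullback of a K\"ahler
form on $Y$ to $i\partial\bar\partial\psi$. Our domain is
\begin{equation}\label{eq5}
\Omega:=\{q\in p^{-1}(U)\mid \rho(q)<0\},\qquad \rho:=\frac QH+\varphi .
\end{equation}

The fibers of $\Omega$ over $U$ are discs, which shrink to points at $bU$. So
$\Omega$ is connected and relatively compact in $X_0$, and $b\Omega$ is connected.
Since $\varphi=0$ on $Z$,
\begin{equation}\label{eq6}
\Omega\cap p^{-1}(Z)=D .
\end{equation}
At a boundary point where $\varphi<1$, we have $Q/H\in(-1,0]$, so that $d\rho\ne0$
along the fiber. At a boundary point where $\varphi=1$, the function $Q/H$ attains
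its minimum on $X_0$, so that $d\rho=d\varphi\ne0$. Thus $b\Omega$ is a real analytic
hypersurface, with defining function $\rho$.

On $\overline\Omega$ we have $Q\le0$. So $\overline\Omega$ is covered by flat
coordinates, and in each of them we have the local defining function
\begin{equation}\label{eq7}
r:=H(s_0+ws_1)\,\rho=|w|^2-1+\kappa\,|t|^2e^{\psi}.
\end{equation}
Its complex Hessian is
\begin{equation}\label{eq8}
r_{V\bar V}=|w_V|^2+\kappa e^{\psi}\left(|t_V+\psi_V\,t|^2+|t|^2\,\psi_{V\bar V}
\right).
\end{equation}
Hence $r$ is plurisubharmonic, and $\Omega$ is pseudoconvex. Suppose that $t\ne0$ and
that (\ref{eq8}) vanishes. Then $\psi_{V\bar V}=0$, so $z_V=0$ and $w_V=0$. It follows
that $\psi_V=0$ and $t_V=0$, and so $V=0$. Therefore $b\Omega$ is strictly
pseudoconvex outside the circle bundle
$$K:=b\Omega\cap p^{-1}(Z).$$
At a point of $K$, the complex tangent space is $\{w_V=0\}$, and the null vectors are
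those with $w_V=0$ and $t_V=0$. They include the horizontal lifts of all vectors
tangent to $Z$.

The same computation, with $m\log(1+|z|^2)$ in place of $\psi$, shows that $\varphi$
is plurisubharmonic, and strictly so off $Z$. Let $C\subset\Omega$ be an irreducible
compact analytic set of positive dimension. It does not lie in a fiber of $p$, since
the fibers of $\Omega$ are discs. As $\varphi$ is constant on $p(C)$, we find that
\begin{equation}\label{eq9}
C\subset D .
\end{equation}

For the second stage, let $Z$ be a curve, and denote by $\tilde Z_1,\ldots,\tilde Z_l$
the normalizations of its irreducible components. Assume that
\begin{equation}\label{eq10}
\text{the pullback of $F$ to each $\tilde Z_j$ has relatively compact holonomy group.}
\end{equation}
This is automatic for a rational component. A relatively compact subgroup of
$SU(1,1)$ fixes a point of the disc. So the pullback $\tilde D_j$ of $D$ to
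$\tilde Z_j$ is the unit disc bundle in a unitary flat line bundle. Let $B\subset D$
be the compact set $\{Q/H\le-\varepsilon\}$, with $\varepsilon>0$ so small that $B$
contains the images of the zero sections of all the $\tilde D_j$. The fibers $B_x$
of $B$ are closed discs. We will prove the following assertion:
\begin{equation}\label{eq11}
\begin{gathered}
\text{if there is a pseudoconvex open set $W$ with $B\subset W\Subset\Omega$,}\\
\text{then $\Gamma$ is relatively compact.}
\end{gathered}
\end{equation}

Fix $j$, and let $\tilde W$ be the inverse image of $W$ in $\tilde D_j$. It is
pseudoconvex and relatively compact in $\tilde D_j$, hence pseudoconvex in the line
bundle. For $q\in\tilde W$, let $\delta(q)$ be the distance from $q$ to the complement
of $\tilde W$ in the fiber through $q$. This is well defined because the line bundle
is unitary. Over a coordinate disc in $\tilde Z_j$, the set $\tilde W$ is a
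pseudoconvex open subset of $\mathbb{C}^2$, and $\delta$ is its Hartogs radius in the
direction of the second variable. Consequently, $-\log\delta$ is plurisubharmonic on
$\tilde W$.

Denote by $\Lambda(q)$ the closure of the leaf of $\tilde D_j$ through $q$. It is
compact, and it meets each fiber in an orbit of the closure of the holonomy group of
$\tilde D_j$. In particular, every leaf in $\Lambda(q)$ is dense in $\Lambda(q)$. Put
$$W_*:=\{q\in \tilde D_j\mid\Lambda(q)\subset\tilde W\}.$$
This set is invariant under parallel transport, and it contains the zero section. If
$q\in W_*$, then $-\log\delta$ attains a maximum on $\Lambda(q)$. By the maximum
principle, it is constant on the leaf through a maximum point. By density and upper
semicontinuity, it is constant on $\Lambda(q)$. Now let $q'$ be a point in the fiber
through $q$ with $|q'-q|<\delta(q)$. Each point of $\Lambda(q')$ is at distance
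$|q'-q|$ from a point of $\Lambda(q)$ in the same fiber, and so $q'\in W_*$. Thus
$W_*$ contains, with each of its points $q$, the disc of radius $\delta(q)$ about $q$
in the fiber. Since $\delta$ is continuous along the fibers, this implies that in each
fiber, $W_*$ is open and closed relative to $\tilde W$. So the component of $0$ in a
fiber of $\tilde W$ is also the component of $0$ in that fiber of $W_*$, and these
components are invariant under parallel transport along $\tilde Z_j$.

For $x\in Z$, let $W_x$ be the component of $W\cap p^{-1}(x)$ that contains $B_x$. By
the choice of $B$, this is the component just considered, for every $j$ and every
point of $\tilde Z_j$ over $x$. Each loop in $Z$ is homotopic to a finite product of
paths that lift to the $\tilde Z_j$. Therefore $W_{x_0}$ is invariant under $\Gamma$.
As $W_{x_0}$ is nonempty and relatively compact in the disc, $\Gamma$ is relatively
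compact. This proves (\ref{eq11}).

In the third stage, $Z$ is any connected curve. We show that near $Z$ in $Y$, the
bundle $F$ is isomorphic to an algebraic vector bundle. Because $\varphi$ is
plurisubharmonic, and strictly so off $Z$, there is a proper holomorphic map from a
neighborhood of $Z$ onto a Stein space that contracts $Z$ to a point and is
biholomorphic elsewhere ([\ref{G2}]). Let $\mathcal{I}$ be the ideal sheaf of $Z$ in
$Y$, and let $Z^{(\nu)}$ be the subspace defined by $\mathcal{I}^\nu$. For a coherent
sheaf $\mathcal{S}$ defined near $Z$, denote by $\mathcal{H}^1(\mathcal{S})$ the
direct limit of the first cohomology groups of $\mathcal{S}$ over the neighborhoods of
$Z$. This is the stalk of the first direct image of $\mathcal{S}$ under the
contraction. We use two standard facts ([\ref{G2}], section~4; [\ref{Ba-St}],
chapters III and IV).
\begin{itemize}
\item[(A)] Since $\OO(1)$ is ample on $Z$, we have
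$\mathcal{H}^1(\mathcal{S}\otimes\OO(\mu))=0$ for all large $\mu$ (relative Serre
vanishing).
\item[(B)] The space $\mathcal{H}^1(\mathcal{S})$ is finite dimensional, and for large
$\nu$, the restriction map
$\mathcal{H}^1(\mathcal{S})\to H^1(Z^{(\nu)},\mathcal{S}/\mathcal{I}^\nu\mathcal{S})$
is injective (Grauert's comparison theorem).
\end{itemize}

For large $\mu$, the restriction of $F\otimes\OO(\mu)$ to $Z$ is generated by its
sections. It has rank two and $Z$ is a curve, so a generic section has no zeros. By
(A), applied to $\mathcal{I}\otimes F$, this section extends to a neighborhood of $Z$
if $\mu$ is large enough. Since $\det F$ is trivial, we obtain an exact sequence
$$0\to\OO(-\mu)\to F\to\OO(\mu)\to0$$
near $Z$. Let $\theta\in\mathcal{H}^1(\OO(-2\mu))$ be its extension class, and choose
$\nu$ as in (B) for $\mathcal{S}=\OO(-2\mu)$. Embed $Y$ in a projective space, and take
two hyperplane sections with no common point on the curve $Z$. Their complements
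$Y_1$ and $Y_2$ are affine and cover $Z$, and $Y_1\cap Y_2$ is affine as well. By GAGA,
the restriction of $\theta$ to $Z^{(\nu)}$ is represented, in the covering by $Y_1$ and
$Y_2$, by an algebraic section of $\OO(-2\mu)$ over $Z^{(\nu)}\cap Y_1\cap Y_2$. This
section extends to an algebraic section over $Y_1\cap Y_2$, which in turn defines an
algebraic extension
$$0\to\OO(-\mu)\to E\to\OO(\mu)\to0$$
on $Y_1\cup Y_2$. The class of $E$ agrees with $\theta$ on $Z^{(\nu)}$. By (B), it
agrees with $\theta$ in $\mathcal{H}^1(\OO(-2\mu))$. So $E$ and $F$ are isomorphic on a
neighborhood of $Z$.

This neighborhood does not depend on $\kappa$, and we choose $\kappa$ so large that it
contains $\overline U$. Then a neighborhood of $\overline\Omega$ in $X_0$ is
biholomorphic to an open subset of the smooth quasi-projective variety $\PP(E)$. Let
$X$ be a smooth projective compactification of $\PP(E)$. It is birational to
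$Y\times\PP^1$, hence rational.

It remains to choose the data. Let $N=n-1$, and let $Z\subset\PP^2\subset\PP^N$ be a
plane quartic whose only singularity is one node. It is irreducible, its normalization
$\tilde Z$ has genus two, and $\pi_1(Z)=\pi_1(\tilde Z)*\mathbb{Z}$. Let $\pi_1(\tilde Z)$
act on the disc through an infinite group of rotations about $0$, and let the generator
of $\mathbb{Z}$ act by a hyperbolic element. The set $K$ has real dimension three, which
gives (a). Condition (\ref{eq10}) holds, but $\Gamma$ is not relatively compact, so (c)
follows from (\ref{eq11}).

Finally, let $C\subset\Omega$ be an irreducible compact analytic set of positive
dimension. By (\ref{eq9}), it is the image of a compact curve in the pullback $\tilde D$
of $D$ to $\tilde Z$. The plurisubharmonic function $|w|^2$ is globally defined on
$\tilde D$, so it is constant on this curve, and then $w$ is locally constant on it. The
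curve is thus a compact leaf of $\tilde D$, and the only compact leaf is the zero
section. The two points of the zero section over the node have different images in $D$,
since a hyperbolic element does not fix $0$. So the zero section is embedded in
$\Omega$. This proves (b), and with it Theorem~\ref{thm1}.
\bigskip

\centerline{4. EXACTNESS OF $\alpha$, AND DOMAINS WITHOUT COMPACT CURVES}
\medskip

We now relate the obstruction found in section~3 to equation (\ref{eq2}). Let $\Omega$
be given by (\ref{eq5}), with $Z$ a curve, and let $\alpha$ be the form associated with
$\rho$.

If $L$ is a null vector at a point of $K$, then (\ref{eq8}) shows that $r_{L\bar V}=0$
for all $V$. So the form associated with the local defining function $r$ vanishes on the
null directions. In view of (\ref{eq7}),
\begin{equation}\label{eq12}
\alpha=-d\log H(s_0+ws_1)\qquad\text{on the null directions.}
\end{equation}
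Take a piecewise smooth loop in $Z$ at $x_0$, with holonomy $\gamma$, and let $\sigma$ be
its horizontal lift to $K$ that starts at the point $w$ of the unit circle. The vector
$s_0+ws_1$ is parallel along $\sigma$. Hence (\ref{eq12}) and (\ref{eq3}) give
\begin{equation}\label{eq13}
\int_\sigma\alpha=\log|\gamma'(w)| .
\end{equation}
For closed $\sigma$, this is the identification of $\alpha$ with the infinitesimal
holonomy, now on leaves that may be singular.

\begin{pro}\label{pro2}
Let $Z$ be a curve, and assume (\ref{eq10}) (for instance, let all components of $Z$ be
rational). Then the following statements are equivalent:
\begin{itemize}
\item[(i)] $\alpha$ is exact;
\item[(ii)] $\Gamma$ is relatively compact in $SU(1,1)$;
\item[(iii)] $\Omega$ has a plurisubharmonic defining function;
\item[(iv)] $\Omega$ has a plurisubharmonic exhaustion function;
\item[(v)] every compact subset of $\Omega$ lies in a pseudoconvex open set that is
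relatively compact in $\Omega$.
\end{itemize}
\end{pro}

\begin{proof}
If $h$ solves (\ref{eq2}), then (\ref{eq13}) gives $|\log|\gamma'||\le2\max|h|$ on the unit
circle, for all $\gamma\in\Gamma$. By (\ref{eq3}), this bounds $|a|+|b|$. So (i) implies
(ii).

If (ii) holds, then $\Gamma$ fixes a point of the disc, and we may choose the parallel
frames so that all transition matrices are diagonal and unitary. The functions $r$ in
(\ref{eq7}) then agree on overlaps. They form a global defining function near
$\overline\Omega$. It is plurisubharmonic by (\ref{eq8}), and the form associated with it
vanishes on the null directions. So (ii) implies both (iii) and (i).

If $r$ is a plurisubharmonic defining function, then $-\log(-r)$ is a plurisubharmonic
exhaustion, so (iii) implies (iv). Taking sublevel sets shows that (iv) implies (v).
That (v) implies (ii) is (\ref{eq11}).
\end{proof}

The domain in Theorem~\ref{thm1} still contains one compact curve. To remove it, we let
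$Z$ be a surface, so that dense leaves can take over the role of the compact ones. We
use only the first stage of section~3. Accordingly, the ambient manifold is K\"ahler,
but we do not assert that it can be taken projective.

\begin{thm}\label{thm3}
Let $n\ge5$. There are a K\"ahler manifold of dimension $n$ and a relatively compact
pseudoconvex domain $\Omega$ in it, with real analytic boundary, such that $\Omega$
contains no compact analytic set of positive dimension and has no plurisubharmonic
exhaustion function. The boundary is strictly pseudoconvex outside a compact set of
real dimension five.
\end{thm}

\begin{proof}
Let $T=\mathbb{C}^2/\Delta$ be a principally polarized abelian surface, embedded in
$\PP^8$ by three times the polarization. Its degree is $18$. A generic projection to
$\PP^4$ is an immersion of $T$ that identifies only finitely many pairs of points. It
identifies at least one pair, because an abelian surface embedded in $\PP^4$ has degree
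$10$ ([\ref{Ha}], Appendix~A, Example~4.1.3). Let $Z\subset\PP^4\subset\PP^{n-1}$ be the
image. A flat disc bundle on $Z$ is obtained from one on $T$ by gluing the fibers over
identified points, and the gluing maps can be prescribed arbitrarily.

Choose a nonzero complex linear form $\ell$ on $\mathbb{C}^2$ whose kernel has dense image
in $T$. This excludes only countably many kernels. Indeed, a complex line whose image is
not dense lies in a real hyperplane spanned by elements of $\Delta$, and a real
hyperplane contains exactly one complex line. View the disc as the upper half plane
$\mathbb{H}$, and let $\tilde D$ be the quotient of $\mathbb{C}^2\times\mathbb{H}$ by
$$(\zeta,w)\mapsto(\zeta+\lambda,\ w+\text{Re}\,\ell(\lambda)),\qquad\lambda\in\Delta .$$
The function
$$c:=w-\text{Re}\,\ell(\zeta)$$
is well defined on $\tilde D$. Its real and imaginary parts are pluriharmonic, and it
identifies each fiber with $\mathbb{H}$. Glue $\tilde D$ to a bundle $D$ over $Z$ in such
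a way that one of the gluing maps is $c\mapsto 2c$, and define $\Omega$ by (\ref{eq5}).
The statements about $b\Omega$ were proved in section~3.

Each level set of $c$ projects diffeomorphically onto $T$. It is foliated by the complex
curves on which $w$ and $\ell(\zeta)$ are constant, and all these curves are dense in it.
Let $u$ be plurisubharmonic on $\Omega$. By (\ref{eq6}), we can pull $u$ back to
$\tilde D$. The maximum principle and upper semicontinuity show, as in section~3, that the
pullback is constant on each level set of $c$. So it has the form $u_0(c)$, and the gluing
forces $u_0(2c)=u_0(c)$. Thus $u$ is constant on the points $c=2^ji$, $j\in\mathbb{Z}$, of
a fiber of $D$. These points accumulate at $b\Omega$, so $u$ is not an exhaustion.

If $\Omega$ contained a compact analytic set of positive dimension, then by (\ref{eq9}),
$\tilde D$ would contain an irreducible one. The function $c$ is constant on such a set.
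Hence so is $\text{Im}\,w$, and it follows that the holomorphic functions $w$ and
$\ell(\zeta)$ are locally constant on it. The set would therefore be a compact leaf of the
foliation of a level set of $c$. This is impossible, as these leaves are dense.
\end{proof}

\begin{rem}\label{rem5}
For the nodal cubic, the representation is a single matrix $\gamma\in SU(1,1)$. By
Proposition~\ref{pro2}, $\Omega$ is weakly 1-complete if and only if $\gamma$ is elliptic
or $\pm I$. If $\gamma$ is hyperbolic, the obstruction is visible on one leaf, as in
Remark~\ref{rem3}. If $\gamma$ is parabolic, it is not. In that case the leaf of $K$
through the fixed point has trivial infinitesimal holonomy, by (\ref{eq13}), and all other
leaves are simply connected. So $\alpha$ has a primitive on each leaf, but these primitives
cannot be chosen uniformly bounded, and $\Omega$ has no plurisubharmonic exhaustion.
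\end{rem}

\newpage

\centerline{REFERENCES}

\begin{enumerate}
\item\label{A-L-S}
Masanori Adachi, Seungjae Lee, and Aeryeong Seo: \ Intermediate pseudoconvexity of
fiber bundles, preprint, arXiv:2606.15533.

\item\label{Ba-St}
Constantin B\u anic\u a and Octavian St\u an\u a\c sil\u a: \ Algebraic Methods in the
Global Theory of Complex Spaces, Wiley, 1976.

\item\label{B-S}
Harold P.\ Boas and Emil J.\ Straube: \ De Rham cohomology of manifolds containing the
points of infinite type, and Sobolev estimates for the $\bar\partial$-Neumann problem,
J.\ Geom.\ Anal. {\bf 3} (1993), 225--235.

\item\label{C-C}
Alberto Candel and Lawrence Conlon: \ Foliations I, Graduate Studies in Mathematics,
vol.~23, American Math.\ Society, 2000.

\item\label{DA}
John P.\ D'Angelo: \ Several Complex Variables and the Geometry of Real Hypersurfaces,
CRC Press, 1993.

\item\label{D-F}
Klas Diederich and John Erik Fornaess: \ A smooth pseudoconvex domain without
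pseudoconvex exhaustion, Manuscripta Math. {\bf 39} (1982), 119--123.

\item\label{D-O1}
Klas Diederich and Takeo Ohsawa: \ A Levi problem on two-dimensional complex manifolds,
Math.\ Ann. {\bf 261} (1982), 255--261.

\item\label{D-O2}
Klas Diederich and Takeo Ohsawa: \ Harmonic mappings and disc bundles over compact
K\"ahler manifolds, Publ.\ Res.\ Inst.\ Math.\ Sci. {\bf 21} (1985), 819--833.

\item\label{E}
Georges Elencwajg: \ Pseudo-convexit\'e locale dans les vari\'et\'es k\"ahl\'eriennes,
Ann.\ Inst.\ Fourier {\bf 25} (1975), 295--314.

\item\label{G1}
Hans Grauert: \ On Levi's problem and the imbedding of real-analytic manifolds, Ann.\ of
Math. {\bf 68} (1958), 460--472.

\item\label{G2}
Hans Grauert: \ \"Uber Modifikationen und exzeptionelle analytische Mengen, Math.\ Ann.
{\bf 146} (1962), 331--368.

\item\label{G3}
Hans Grauert: \ Bemerkenswerte pseudokonvexe Mannigfaltigkeiten, Math.\ Z. {\bf 81}
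(1963), 377--391.

\item\label{Ha}
Robin Hartshorne: \ Algebraic Geometry, Graduate Texts in Mathematics, vol.~52, Springer,
1977.

\item\label{Hi}
Andr\'e Hirschowitz: \ Pseudoconvexit\'e au-dessus d'espaces plus ou moins homog\`enes,
Invent.\ Math. {\bf 26} (1974), 303--322.

\item\label{K}
Takayuki Koike: \ Ueda theory for compact curves with nodes, Indiana Univ.\ Math.\ J.
{\bf 66} (2017), 845--876.

\item\label{N}
Terrence Napier: \ Convexity properties of coverings of smooth projective varieties,
Math.\ Ann. {\bf 286} (1990), 433--479.

\item\label{O}
Takeo Ohsawa: \ $L^2$ Approaches in Several Complex Variables, second edition, Springer
Monographs in Mathematics, Springer, 2018.

\item\label{Se}
Aeryeong Seo: \ Weakly 1-completeness of holomorphic fiber bundles over compact K\"ahler
manifolds, J.\ London Math.\ Soc. {\bf 106} (2022), 2305--2341.

\item\label{S-S}
Emil J.\ Straube and Marcel K.\ Sucheston: \ Levi foliations in pseudoconvex boundaries and
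vector fields that commute approximately with $\bar\partial$, Trans.\ Amer.\ Math.\ Soc.
{\bf 355} (2003), 143--154; arXiv:math/0009136.
\end{enumerate}

\end{document}
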